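# Polynomial mixing, sharp rates and Lebesgue spectrum for time-changes of Heisenberg nilflows

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every Heisenberg nilflow, and for all those of bounded type, every non-trivial time-change of Sobolev class $W^r$, $r>7/2$, is polynomially mixing. For a prevalent smooth time-change, correlations decay like $t^{-1/2+\varepsilon}$, this exponent is optimal, and the spectrum is Lebesgue with countable multiplicity. Polynomial mixing and countable Lebesgue spectrum also hold for prevalent time-changes of almost every nilflow on a non-abelian two-generator nilmanifold of any step.

## 1. Introduction

### Setting

Let $\phi_s$ be a minimal nilflow, with generator $X$, on a compact quotient $M$ of the three-dimensional Heisenberg group. Let $Z$ generate the centre and let $\mu$ be the Haar probability measure. After multiplying $X$ and $Z$ by constants we have the standard model (see [AFU], [FK1, §8])
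$$M=(\mathbb T^2\times\mathbb R)/\big((p,u+1)\sim(Rp,u)\big),\qquad R(x,z)=(x+\theta,\ z+Kx+\beta),$$
with $X=\partial_u$, $Z=\partial_z$ and $d\mu=dp\,du$. Here $K\ge1$ is an integer, and the *frequency* $\theta$ is the slope of the linear flow on the toral factor. We write
$$e(x)=e^{2\pi ix},\quad e_{m,n}(x,z)=e(mx+nz),\quad S_NF=\sum_{0\le k<N}F\circ R^k,\quad \mathcal S_sf=\int_0^sf\circ\phi_u\,du .$$
The norm of the $L^2$ Sobolev space $W^r$ is $\|\cdot\|_r$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$.

For $\rho>0$, the time-change $\psi_t$ is the flow of $V=X/\rho$. Thus $\psi_tP=\phi_{\tau}P$, where $\tau=\tau(P,t)$ solves $\mathcal S_\tau\rho(P)=t$. It preserves $\rho\,d\mu$. Put $\bar\rho=\int\rho\,d\mu$, call $h$ *centred* if $\int h\rho\,d\mu=0$, and let
$$C_{h,g}(t)=\int h\circ\psi_t\cdot\bar g\,\rho\,d\mu .$$

### Previous results

Avila, Forni and Ulcigrai [AFU] proved that, within a dense class, non-trivial time-changes are mixing. This was extended to higher step, without rates, in [Ra] and [AFRU].

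The best rates I know of are those of Forni and Kanigowski [FK1]. For a generic class of time-changes in $W^r$, $r>7/2$, they prove:

- decay $t^{-\delta}$, with an unspecified $\delta>0$, for nilflows of bounded type (a set of measure zero);
- the sub-polynomial decay $t^{-1/(1+\log^\delta t)}$, for any $\delta>1/2$, for almost every nilflow.

Their proof uses analyticity. It requires the values of the invariant distributions on the time-change to decay at least exponentially in the central frequency. They leave open polynomial decay for typical nilflows, the size of the exponent, and absolute continuity of the spectrum. Problem 1 of [AFRU] asks whether all non-trivial smooth time-changes are mixing, or weakly mixing, even in the Heisenberg case. Problem 3 there asks for rates in higher step.

### New results

Let $q_k$ be the denominators of the convergents of $\theta$. Let $\mathcal D$ be the set of irrational $\theta$ such that

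- **(D1)** $\|q\theta\|\ge c/(q\log^2 2q)$ for some $c>0$ and all $q\ge1$;
- **(D2)** $\liminf_{N\to\infty}\#\{k:N^a\le q_k\le N\}/\log N>0$ for every $a\in(0,1)$.

This set contains all numbers of bounded type. It has full measure, by Borel–Cantelli and the Khinchin–Lévy theorem that $k^{-1}\log q_k$ converges almost everywhere to a positive constant.

**Theorem A.** *Let $\theta\in\mathcal D$, $r>7/2$, and let $\rho\in W^r(M)$ be any positive function. Exactly one of the following holds.*

*(a) $\rho-\bar\rho=Xv$ with $v$ continuous. Then $\psi_t$ is topologically conjugate to $\phi_{t/\bar\rho}$.*

*(b) There are $C,\delta>0$ such that, for all $t$, all centred $h\in W^3$ and all $g$ with $g,Zg\in L^2$,*
$$|C_{h,g}(t)|\le C(1+|t|)^{-\delta}\|h\|_3(\|g\|_0+\|Zg\|_0).$$

This implies both main theorems of [FK1]. It gives a power rate on a set of full measure and removes the genericity assumption.

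To describe typical time-changes, fix a real $\kappa\in C_c^\infty(1/2,1)$ of integral 1. For $F$ on $\mathbb T^2$ put $F^\sharp(p,u)=\kappa(u)F(p)$ for $0\le u\le1$. Define
$$\Xi=\xi_0+\sum_{n\ge1}\ \sum_{0\le m<Kn}\sigma_n\big(\xi_{m,n}\operatorname{Re}e_{m,n}^\sharp+\xi'_{m,n}\operatorname{Im}e_{m,n}^\sharp\big),\qquad \sigma_n=e^{-(\log n)^{3/2}}.$$
The coefficients are independent real random variables with a common smooth, compactly supported density. The values of $\Xi$ lie in a compact subset of $C^\infty(M)$, which is close to $0$ if the support of the density is.

**Theorem B.** *Let $\theta\in\mathcal D$, let $\rho_0\in C^\infty(M,\mathbb R)$ be arbitrary, and put $\rho=\rho_0+\Xi$. Almost surely on the event $\{\rho>0\}$, the following hold. In (i) and (ii), $\varepsilon>0$ is arbitrary, $C=C(\rho,\varepsilon)$, and $h,g\in W^6$ are centred.*

*(i) $|C_{h,g}(t)|\le C(1+|t|)^{-1/2+\varepsilon}\|h\|_6\|g\|_6$ for all $t$.*

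*(ii) $\int_T^{2T}|C_{h,g}(t)|^2dt\le CT^{-1/2+\varepsilon}\|h\|_6^2\|g\|_6^2$ for all $T\ge1$.*

*(iii) For some smooth centred $h=g$, neither (i) nor (ii) holds with an exponent less than $-1/2$.*

*(iv) The flow $\psi_t$ has Lebesgue spectrum of countably infinite multiplicity.*

Since $\rho_0$ is arbitrary, these properties are prevalent in the sense of [HSY]. In particular they hold on a $C^\infty$-dense set of time-changes.

Now let $\mathcal G$ be a simply connected non-abelian nilpotent Lie group with lower central series $(\mathcal G_k)$ and $\dim\mathcal G/\mathcal G_2=2$. All filiform groups are examples. Then $\mathcal G/\mathcal G_3$ is the Heisenberg group, so a nilflow on a compact quotient $\tilde M$ of $\mathcal G$ has a Heisenberg factor $\pi:\tilde M\to M$.

**Theorem C.** *Suppose this factor has frequency $\theta\in\mathcal D$. Let $\rho_0\in C^\infty(\tilde M,\mathbb R)$ be arbitrary and put $\rho=\rho_0+\Xi\circ\pi$. Almost surely on $\{\rho>0\}$, the time-change has countable Lebesgue spectrum, and*
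$$|C_{h,g}(t)|\le C(\rho,\varepsilon)(1+|t|)^{-1/5+\varepsilon}\|h\|_r\|g\|_r,\qquad r=\dim\tilde M+3,$$
*for all $\varepsilon>0$ and all centred $h,g\in W^r$.*

Theorem A answers Problem 1 of [AFRU] for Heisenberg nilflows with $\theta\in\mathcal D$, and Theorem C is a partial answer to Problem 3. The exponent in Theorem A may depend on $\rho$. I do not claim Theorems B and C for every non-trivial time-change.

The proof of Theorem A replaces analyticity by porosity of level sets in the time direction, and ends with a shearing argument as in [FU, FK1]. Theorems B and C rest on a bound for the probability that two orbit segments have nearly the same Fourier coefficients. We combine it with averaging over parameters, in the spirit of random cocycles [HP] and of the transversality method [PS].

Throughout, $\theta\in\mathcal D$. Constants in $\ll$ and $O(\cdot)$ may depend on the nilflow, on fixed functions and on $\varepsilon$, but not on base points. We use the standard facts $q_{k+2}\ge2q_k$, $\|q_{k-1}\theta\|<1/q_k$, and $\|q\theta\|>1/(2q_k)$ for $0<q<q_k$. By (D1), $q_k\ll q_{k-1}\log^22q_{k-1}$.

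## 2. Weyl sums

We use the following classical bound [FJK, Theorem 6]. If $(a,q)=1$ and $|\alpha-a/q|\le q^{-2}$, then uniformly in $\alpha'\in\mathbb R$,
$$\Big|\sum_{0\le j<N}e(\alpha j^2+\alpha' j)\Big|\ll Nq^{-1/2}+q^{1/2}.\tag{1}$$

For $F$ on $\mathbb T^2$, let $F^\perp$ be the sum of its Fourier modes with $n\ne0$. Put $|F|_*=\sum|n|^{1/2}|\hat F(m,n)|$. By Cauchy–Schwarz, $|F|_*\ll\|F\|_r$ for $r>3/2$.

**Lemma 1.** *The following hold uniformly in $\eta\in\mathbb R$.*

*(a) If $F=F^\perp$ and $N\le q_k$, then $|\sum_{j<N}e^{i\eta j}F\circ R^j|\ll|F|_*\sqrt{q_k}$. In particular this sum is $O(|F|_*\sqrt N\log2N)$ for all $N\geq 1$.*

*(b) If $H\in W^r(M)$, $r>3/2$, has zero mean and $s\ge0$, then*
$$\Big|\int_0^se^{i\eta u}H\circ\phi_u\,du\Big|\ll(1+|\eta|\sqrt s)\sqrt s\,\log(2+s)\,\|H\|_r .$$

*Proof.* (a) For $F=e_{m,n}$ we get a sum (1) with $\alpha=Kn\theta/2$. By Dirichlet's theorem there are coprime $a,q$ with $1\le q\le8q_k$ and $|q\alpha-a|\le1/(8q_k)$. Then $\|Knq\theta\|\le1/(4q_k)$, so $K|n|q\ge q_k$. Hence (1) is $O(\sqrt{|n|q_k})$. Now sum over the modes. For the last assertion take the least $q_k\ge N$.

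(b) Since $\|H\|_\infty\ll\|H\|_r$, we may assume $s\ge2$. Up to a phase and an error $O(\|H\|_\infty)$, the integral is a twisted sum of length at most $s$ of $F=\int_0^1e^{i\eta u}H(\cdot,u)\,du$. Part (a) handles $F^\perp$. The constant term satisfies $|\hat F(0,0)|\le|\eta|\|H\|_\infty$. By partial summation, a mode $(m,0)$ with $m\ne0$ contributes $O((1+s|\eta|)|\hat F(m,0)|/\|m\theta\|)$. These contributions are summable by (D1). ∎

## 3. Proof of Theorem A

### The dichotomy

The functions $e_{m,n}\circ R^j$, for $n\neq0$, $0\le m<K|n|$ and $j\in\mathbb Z$, are unimodular multiples of $e_{m+jKn,n}$. They therefore form an orthonormal basis of $\{F=F^\perp\}$. For $F$ with absolutely convergent Fourier series, write
$$F^\perp=\sum c_{m,n,j}\,e_{m,n}\circ R^j,\qquad D_{m,n}(F)=\sum_jc_{m,n,j}.$$
The $D_{m,n}$ are Katok's invariant distributions [Ka]. The function $e_{m,n}\circ R^j-e_{m,n}$ is the coboundary of a trigonometric polynomial bounded by $|j|$. So if $F\in W^{r}(\mathbb T^2)$ with $r>2$, then
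$$F^\perp=\sum D_{m,n}(F)\,e_{m,n}+v\circ R-v\quad\text{with $v$ continuous.}\tag{2}$$

Let $\Phi=\int_0^1\rho(\cdot,u)\,du\in W^r(\mathbb T^2)$. Suppose all $D_{m,n}(\Phi)$ vanish. By (2), and by (D1) for the modes $(m,0)$, we get $\Phi-\bar\rho=v\circ R-v$ with $v$ continuous. Extend $v$ to $M$ by $v(p,u)=v(p)+\mathcal S_u(\rho-\bar\rho)(p,0)$. This gives (a), with conjugacy $P\mapsto\phi_{v(P)/\bar\rho}P$. Nilflows are not mixing, so (a) excludes (b).

Assume from now on that some $D_{m,n}(\Phi)\ne0$, and put $F=\partial_z^2\Phi$. Then $F=F^\perp$, $|F|_*<\infty$, and $D_{m,n}(F)=-4\pi^2n^2D_{m,n}(\Phi)\neq0$.

### Level sets in time are porous

**Lemma 2.** *There are $c>0$ and integers $i,k_0$ with the following property. For $k\ge k_0$, $p\in\mathbb T^2$ and $w\in\mathbb R$, any $3q_{k+i}$ consecutive non-negative integers include $q_{k-i}$ consecutive integers $j$ with $|S_jF(p)-w|>c\sqrt{q_k}$.*

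*Proof.* By changing $p$ and $w$ we may assume that the interval starts at $0$. Define $c$ by $|D_{m,n}(F)|=12c$. By Lemma 1(a) there is a Fourier truncation $F_0$ of $F$ with $|D_{m,n}(F_0)|>9c$ and $|S_{q_k}(F-F_0)|\le4c\sqrt{q_k}$ for all $k$.

Put $h=q_k$, $\ell=q_{k+i}$ and $A=|S_hF_0|^2$. By (2) and orthonormality, $\int A\ge81c^2h$ for large $k$. The trigonometric polynomial $A$ is $O(h)$, and has degree $O(h)$ in $x$ and $O(1)$ in $z$. Hence $|A^\perp|_*\ll h^{3/2}$ by Cauchy–Schwarz. By Bernstein's inequality, the function $A-A^\perp$ of $x$ has variation $O(h^2)$. Lemma 1(a) and the Denjoy–Koksma inequality give
$$\ell^{-1}S_\ell A(p)\ge81c^2h-O(h^{3/2}\ell^{-1/2}+h^2\ell^{-1})\ge64c^2h$$
if $i$ is a large enough constant.

So some $j<\ell$ has $|S_hF(R^jp)|\ge4c\sqrt h$. One of $S_jF(p)$ and $S_{j+h}F(p)$ is therefore at distance at least $2c\sqrt h$ from $w$. During the next $q_{k-i}$ steps the sum moves by $O(\sqrt{q_{k-i}})$, which is less than $c\sqrt h$ for large $i$. ∎

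**Lemma 3.** *For each $a\in(0,1)$ there is $\delta>0$ such that, uniformly in $p$ and $w$,*
$$\#\{0\le j<J:|S_jF(p)-w|\le J^{a/2}\}\ll J^{1-\delta}.$$

*Proof.* Call this set $E$, and fix $a<a'<a''<1$. By (D2), for large $J$ there is a progression $k_0'<\dots<k_d'$ of step $2i+8$ with $d\gg\log J$ and $J^{a'}\le q_{k'_0}\le q_{k'_d+i}\le J^{a''}$. Put
$$\ell_b=3q_{k'_b+i},\qquad g_b=q_{k'_b-i}.$$
Then $g_b\ge4\ell_{b-1}$. Let $\nu_b$ be the largest density of $E$ in an interval of $\ell_b$ non-negative integers.

By Lemma 2, such an interval has a gap of length $g_b$ that misses $E$. The rest is covered by intervals of length $\ell_{b-1}$ of total length at most $\ell_b-g_b+2\ell_{b-1}$. Thus $\nu_b\le(1-g_b/(2\ell_b))\nu_{b-1}$.

By telescoping, $\prod_{b=1}^dg_b/\ell_b\ge1/J$. The AM–GM inequality gives $\sum_{b=1}^d g_b/\ell_b\ge dJ^{-1/d}\gg\log J$. Hence $\nu_d\le J^{-\delta}$ for some $\delta>0$. Since $\ell_d\le J$, the lemma follows. ∎

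### Small values at a fixed time

**Proposition 4.** *For each $\eta\in(0,1/2)$ there is $\delta>0$ with*
$$\operatorname{Leb}\{|S_N\partial_z\Phi|\le N^{1/2-\eta}\}\ll N^{-\delta}.$$

*Proof.* Fix $0<\alpha<\min(1,r-7/2)$ and put $\eta'=\alpha\eta/4$. Let $W=\sum_{k<N}(k/N)F\circ R^k$. Then
$$\partial_xS_N\partial_z\Phi=KN\,W+O(N),\qquad W\circ R-W=F\circ R^N-N^{-1}(S_NF)\circ R.\tag{3}$$

Let $J=\lfloor N^{1-3\eta'/2}\rfloor$. By the second identity and Lemma 1, for $j<J$,
$$W(R^jp)=W(p)+S_jF(R^Np)+o(N^{1/2-\eta'}).$$
For some $a<1$ and all large $N$ we have $2N^{1/2-\eta'}\le J^{a/2}$. By Lemma 3, every orbit segment of length $J$ visits the set $E=\{|W|\le N^{1/2-\eta'}\}$ at most $O(J^{1-\delta})$ times. Integrating over $p$ gives $\operatorname{Leb}E\ll J^{-\delta}$.

Replacing $x$ by $x+y$ multiplies $e_{m,n}\circ R^k$ by $e(my+Knky)$. By partial summation and Lemma 1(a),
$$|W(x+y,z)-W(x,z)|\ll\sqrt N\log N\sum|n|^{1/2}|\hat F(m,n)|\min\{1,(|m|+|n|)N|y|\}.$$
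Since $F\in W^{r-2}$, this is $O((N|y|)^\alpha\sqrt N\log N)$.

Cut each circle $\{z=\text{const}\}$ into arcs of length $\asymp N^{-1-\eta/2}$. On each arc, $W$ varies by $O(N^{1/2-2\eta'}\log N)$. So on an arc not contained in $E$, the derivative in (3) has constant sign and modulus $\gg N^{3/2-\eta'}$. The set in the statement occupies a proportion $O(N^{-\eta/2+\eta'})=O(N^{-\eta/4})$ of such an arc. The other arcs lie in $E$. ∎

### Shearing

Normalise $\|h\|_3=\|g\|_0+\|Zg\|_0=1$, and put $G=g\rho$. Note that $\rho\in C^2$ and $h\in C^1$. It suffices to treat large positive $t$, since we may replace $X$ by $-X$. Differentiating $\mathcal S_\tau\rho=t$ along $Z$ gives, for $f\in C^1$,
$$Z(f\circ\psi_t)=(Zf)\circ\psi_t-\mathcal S_{\tau(\cdot,t)}(Z\rho)\cdot(Vf)\circ\psi_t.\tag{4}$$

Let $L=t^{1/10}$ and write $h=h_L+Vv$, where
$$h_L=\frac1L\int_0^Lh\circ\psi_s\,ds=\frac1L\mathcal S_{\tau(\cdot,L)}(h\rho),\qquad v=-\int_0^L\Big(1-\frac sL\Big)h\circ\psi_s\,ds.\tag{5}$$
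Lemma 1 gives $h_L=O(L^{-1/3})$. Also $v=O(L)$, $Vv=O(1)$ and, by (4), $Zv=O(L^2)$.

Put $N=\lfloor t/\bar\rho\rfloor$ and $\Delta=\mathcal S_N(Z\rho)$. Apply Lemma 1(b) to $\rho-\bar\rho$, $Z\rho$ and $Z^2\rho$ in turn. We obtain
$$|\tau(\cdot,t)-N|\ll\sqrt t\log t,\qquad|\mathcal S_{\tau(\cdot,t)}(Z\rho)-\Delta|\ll t^{1/3},\qquad|Z\Delta|\ll\sqrt t\log t.$$
So (4) yields $\Delta\cdot(Vv)\circ\psi_t=-Z(v\circ\psi_t)+O(t^{1/3})$.

Let $A=t^{2/5}$ and $b=\Delta/(\Delta^2+A^2)$. Then $|b|\le1/A$ and $|Zb|\le|Z\Delta|/A^2$. Integration by parts gives
$$\int b\Delta\,(Vv)\circ\psi_t\;\bar G\,d\mu=\int v\circ\psi_t\;Z(b\bar G)\,d\mu+O(t^{1/3}/A)=O(t^{-1/15}).$$

The remaining weight $1-b\Delta=A^2/(\Delta^2+A^2)$ lies in $[0,1]$. It is at most $t^{-1/10}$ outside the set $\{|\Delta|\le t^{9/20}\}$. Since $\Delta(p,u)=S_N\partial_z\Phi(p)+O(1)$, Proposition 4 with $\eta=1/25$ shows that this set has measure $O(t^{-\delta})$. By Cauchy–Schwarz, $|C_{h,g}(t)|\ll t^{-1/30}+t^{-\delta/2}$. This proves Theorem A. ∎

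## 4. Orbit segments rarely have the same Fourier coefficients

For a finite complex measure $\nu$ on $\mathbb T^2$ and $n\ge1$, define the seminorm $|\nu|_n$ by
$$|\nu|_n^2=\frac1{Kn}\sum_{0\le m<Kn}|\nu(e_{m,n})|^2 .$$
Let $\gamma_p^N=\sum_{0\le k<N}\delta_{R^kp}$. Given $T\geq 2$, put
$$\Lambda=\log T,\qquad B=\lfloor e^{\sqrt\Lambda}\rfloor,\qquad n_1=B^6,\qquad n_2=B^7 .$$
Thus $B=T^{o(1)}$, while $B$ eventually exceeds every power of $\Lambda$.

**Proposition 5.** *For every $\varepsilon>0$, uniformly in $L\ge1$,*
$$\sum_{T/4\le N\le2T}\ \sup_p\ \operatorname{Leb}\{p':|\gamma^N_{p'}-\gamma^N_p|_n\le L\text{ for }n=n_1,n_2\}\ll T^{\varepsilon-1}L^4 .$$

The idea is that a transverse displacement of a segment has an effect linear in $n$, while a displacement along the orbit has an effect bounded in $n$. Two values of $n$ therefore separate them.

*Proof.* We may assume $T$ is large. For an integer $J\ge1$ let $Q=JKn$, and define
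$$[\nu]_{n,J}^2=\frac1J\sum_{0\le j<J}|R^j_*\nu|_n^2=\frac1Q\sum_{0\le m<Q}|\nu(e_{m,n})|^2 .$$
By the triangle inequality,
$$\big|[\nu]_{n,J}-|\nu|_n\big|\le\max_{j<J}|R_*^j\nu-\nu|_n .\tag{6}$$
We will use the identity
$$R^j_*\gamma^h_p-\gamma^h_p=\gamma^j_{R^hp}-\gamma^j_p.\tag{7}$$

Let $d_Q(x)=Q^{-1}\sum_{0\le m<Q}e(mx)$, so that $|d_Q(x)|\le\min\{1,1/(2Q\|x\|)\}$. For $h\le2T$, the points $x+i\theta$ with $|i|<h$ are $\gg1/(h\Lambda^2)$ apart, by (D1). If $i_0$ indexes a point nearest to $0$, then
$$\sum_{|i|<h,\ i\ne i_0}|d_Q(x+i\theta)|\ll h\Lambda^3/Q .\tag{8}$$
Expanding the square, we get
$$\Big[\sum_{k<h}c_k\delta_{R^kp}\Big]_{n,J}^2=\big(1+O(h\Lambda^3/Q)\big)\sum_{k<h}|c_k|^2.\tag{9}$$

**Step 1: an upper bound.** *For all $n\ge1$ and $h\le2T$ we have $|\gamma_p^h|_n\le\Lambda^2\sqrt h$.*

We argue by induction on $h$, taking $J=\lceil h/16\rceil$. By (6), (7) and (9),
$$|\gamma^h_p|_n\le O(\Lambda^{3/2}\sqrt h)+2\Lambda^2\sqrt{h/16}\le\Lambda^2\sqrt h .$$
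By partial summation, inserting weights $c_k$ costs at most a factor $\max|c_k|+\sum|c_{k+1}-c_k|$.

**Step 2: transverse displacements.** *Let $T/4\le N\le2T$ and $p'=p+(y,z)$, where $w:=|z|+KN|y|\le B^{-8}$. Then for $n=n_1,n_2$,*
$$nw\sqrt N\ll|\gamma^N_{p'}-\gamma^N_p|_n\ll\Lambda^2nw\sqrt N .$$

Put $c_k=z+Kky$ and $\nu=\sum_{k<N}c_k\delta_{R^kp}$. We have
$$\gamma^N_{p'}(e_{m,n})=e(my)\sum_{k<N}e(nc_k)\,e_{m,n}(R^kp).$$
By Step 1, dropping the factor $e(my)$ costs $O(n|y|\Lambda^2\sqrt N)$ in the seminorm. Replacing $e(nc_k)-1$ by $2\pi inc_k$ costs $O((nw)^2\Lambda^2\sqrt N)$. Since $|y|\le w/N$ and $nw\le1/B$,
$$|\gamma^N_{p'}-\gamma^N_p|_n=2\pi n|\nu|_n+o(nw\sqrt N).$$
The upper bound now follows from Step 1.

For the lower bound take $J=\lceil N/B\rceil$. For $j<J$, the measure $R^j_*\nu-\nu$ consists of two end pieces of length $j$, with linear weights of size $O(w)$, and a middle piece with constant weight $-Kjy$. Its seminorm is $O(\Lambda^2w\sqrt j)=o(w\sqrt N)$. Since $\sum c_k^2\asymp w^2N$, (6) and (9) give $|\nu|_n\gg w\sqrt N$.

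**Step 3: nearly equal segments.** *Let $1\le h\le T$, and let $p,p'$ have first coordinates $x,x'$. If $|\gamma^h_{p'}-\gamma^h_p|_{n_1}\le\sqrt{h/B}$, then $\|x'-x+i\theta\|\le1/(Bh)$ for some $|i|\le h/B$.*

Take $J=\lceil h/B^2\rceil$, so that $Q\ge hB^4$. By (6), (7) and Step 1,
$$[\gamma^h_{p'}-\gamma^h_p]^2_{n_1,J}\le(1+o(1))\,h/B.$$
Expanding the square and using (8), the left side is at least
$$2h-2(h-|i|)\,|d_Q(x'-x+i\theta)|-O(h\Lambda^3B^{-4})$$
for some $|i|<h$. Hence $(h-|i|)|d_Q(x'-x+i\theta)|\ge h-h/B$. This forces $|i|\le h/B$ and $\|x'-x+i\theta\|\le1/Q$.

**Step 4: counting.** Fix $N$ and $p$, and let $E$ be the set in the statement. Any two points of $E$ give segments at distance at most $2L$ in both seminorms.

The largest $q_k\le T$ is $\gg T/\Lambda^2$. So the points $j\theta$, $0\le j<T$, leave gaps of length $O(\Lambda^2/T)$. Hence the images of the strip $[0,B/T]\times\mathbb T$ under $R^j$, $0\le j<T$, cover $\mathbb T^2$. Cut the strip into $B^{19}$ boxes of size $B^{-9}T^{-1}\times B^{-9}$. Fix a box $\mathcal B$, and let
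$$\mathcal J=\{0\le j<T:E\cap R^j\mathcal B\ne\emptyset\}.$$

Take $p_1\in E\cap R^j\mathcal B$ and $p_2\in E\cap R^{j+h}\mathcal B$, with $0\le j\le j+h<T$. Then $p_2=R^hp_1+(y,z)$ with $w=|z|+KN|y|\ll B^{-9}$, and
$$\gamma^N_{p_2}-\gamma^N_{p_1}=\big(\gamma^N_{p_2}-\gamma^N_{R^hp_1}\big)+\big(\gamma^h_{R^Np_1}-\gamma^h_{p_1}\big).\tag{10}$$
If $h=0$, Step 2 gives $w\ll L/\sqrt N$. Therefore
$$\operatorname{Leb}(E\cap R^j\mathcal B)\ll L^2/T^2.\tag{11}$$

Suppose instead that $h\ge B^2L^2$. Using (10) with $n=n_2$, Steps 1 and 2 give $n_2w\sqrt N\ll\Lambda^2\sqrt h$. Using (10) with $n=n_1$, we then get
$$|\gamma^h_{R^Np_1}-\gamma^h_{p_1}|_{n_1}\ll L+\Lambda^2n_1w\sqrt N\ll\Lambda^4\sqrt h/B .$$
So Step 3 applies. If $B^l<h\le B^{l+1}$, it shows that
$$N\theta\in E_l:=\{x\in\mathbb T:\|x+i\theta\|\le B^{-l-1}\text{ for some }|i|\le B^l\}.$$

Let $l_0=O(\sqrt\Lambda)$ be the largest $l$ with $B^l<T$. Put $b(N)=\#\{0\le l\le l_0:N\theta\in E_l\}$. Let $v_l$ be the largest number of points of $\mathcal J$ in a closed interval of length $B^l$.

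We always have $v_{l+1}\le Bv_l$. If $B^l\ge B^2L^2$ and $N\theta\notin E_l$, then no two points of $\mathcal J$ differ by an amount in $(B^l,B^{l+1}]$, so $v_{l+1}=v_l$. At the first $l$ with $B^l\ge B^2L^2$ we have $v_l\ll B^3L^2$. Thus $\#\mathcal J\ll B^3L^2B^{b(N)}$. With (11), this gives
$$\operatorname{Leb}E\ll B^{22}L^4T^{-2}B^{b(N)}.\tag{12}$$

**Step 5: averaging over $N$.** The arcs forming $E_l$ have length $2B^{-l-1}$, and their centres are $\gg1/(\Lambda^2B^l)$ apart. So those meeting a given arc of length $a\ge B^{-l}$ have total length at most $C\Lambda^2a/B$.

Let $S\subset\{0,\dots,l_0\}$, and apply this to the elements of $S$ in increasing order. We find that $\bigcap_{l\in S}E_l$ is covered by arcs of length at least $1/(BT)$, with total length at most $(C\Lambda^2/B)^{|S|}$. By (D1), an arc of length $a\ge1/(BT)$ contains $O(BTa)$ points $N\theta$ with $1\le N\le2T$. Hence
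$$\sum_{N\le2T}B^{b(N)}\ll BT\sum_SB^{|S|}(C\Lambda^2/B)^{|S|}=BT(1+C\Lambda^2)^{l_0+1}=T^{1+o(1)} .$$
Together with (12), this proves the proposition. ∎

## 5. Averaging over the time-change

We work on $\tilde M$, allowing $\tilde M=M$, and keep the letters $\phi,\mu,\mathcal S$. For real $\rho$ and $\lambda$, the operators
$$U_sH=e^{-i\lambda\mathcal S_s\rho}\,H\circ\phi_s$$
form a unitary group on $L^2(\mu)$.

Fix an even smooth real function $\chi_0$, equal to 1 on $[-5/4,5/4]$ and supported in $[-3/2,3/2]$. Put $\chi(s)=(\chi_0(s)-\chi_0(2s))1_{s>0}$. For $T\ge2$ define
$$I_T(\lambda;H,G)=\int\chi(s/T)\langle U_sH,G\rangle\,ds .$$
Suppose $\rho>0$, $H=h\rho$ and $G=g\rho$. The substitution $t=\mathcal S_s\rho$ gives
$$I_T(\lambda;H,G)=\int e^{-i\lambda t}C^T_{h,g}(t)\,dt,\qquad C^T_{h,g}(t):=\int\chi\big(\tau(\cdot,t)/T\big)\,h\circ\psi_t\;\bar g\rho\,d\mu.\tag{13}$$
The estimates of this section do not require $\rho>0$.

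**Proposition 6.** *Let $\rho=\rho_0+\Xi\circ\pi$, $\lambda\ne0$, $L=1+1/|\lambda|$ and $\varepsilon>0$. Let $H,G$ be non-random.*

*(a) If $H,G$ are bounded and measurable, then $\mathbb E|I_T(\lambda;H,G)|^2\ll T^{\varepsilon-1}L^5\|H\|_\infty^2\|G\|_\infty^2$.*

*(b) If $\tilde M=M$ and $H,G\in W^2$ have zero mean, then $\mathbb E|I_T(\lambda;H,G)|^2\ll T^\varepsilon\min(1,L^2/T)\|H\|_2^2\|G\|_2^2$.*

We need two lemmas.

**Lemma 7.** *With $\rho,\lambda,L$ as above, let $L\le\ell\le L^2$. Let $\mathcal A(s,P)$ be a random function, supported in $T/2\le s\le2T$ and smooth in each coefficient of $\Xi$. Suppose that for all $k\ge0$,*
$$|\partial_{\xi_0}^k\mathcal A|\ll_k(\log T)^{O_k(1)}(\ell/L)^k,\qquad|\partial_\xi^k\mathcal A|\ll_k(\log T)^{O_k(1)},$$
*the latter uniformly over all other coefficients $\xi$. Then*
$$\mathbb E\Big|\iint e^{-i\lambda\mathcal S_s\rho(P)}\mathcal A(s,P)\,ds\,d\mu\Big|^2\ll T^{\varepsilon-1}\ell L^4 .$$

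*Proof.* Expand the square as an integral over $(s,P,s',P')$, and take the expectation inside. The phase is affine in each coefficient, and $|\lambda|\ge1/L$.

The slope in $\xi_0$ is $-\lambda(s-s')$. Repeated integration by parts in $\xi_0$ shows that the expectation is $O(T^{-10})$ unless $|s-s'|\le T^\varepsilon\ell$.

For $n=n_1,n_2$ we have $\sigma_n=e^{-O(\Lambda^{3/4})}=T^{-o(1)}$. Integration by parts in $\xi_{m,n}$ or $\xi'_{m,n}$ shows that the expectation is also $O(T^{-10})$ unless
$$|\mathcal S_se^\sharp_{m,n}(\pi P)-\mathcal S_{s'}e^\sharp_{m,n}(\pi P')|\le T^\varepsilon L\qquad(n=n_1,n_2,\ \ 0\le m<Kn).$$

Suppose both conditions hold. Write $\pi P=(p,u)$ and $\pi P'=(p',u')$ with $u,u'\in[0,1)$, and let $N=\lfloor s\rfloor$. By Lemma 1(a), the two integrals differ from $S_Ne_{m,n}(p)$ and $S_Ne_{m,n}(p')$ by $O(\sqrt{nT^\varepsilon\ell}\,\log T)=O(T^\varepsilon L)$. So $|\gamma^N_p-\gamma^N_{p'}|_n\ll T^\varepsilon L$ for $n=n_1,n_2$.

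By Proposition 5, such quadruples have measure $O(T^\varepsilon\ell\cdot T^{\varepsilon-1}(T^\varepsilon L)^4)$. Since $\varepsilon$ is arbitrary, the lemma follows. ∎

Taking $\ell=L$ and $\mathcal A=\chi(s/T)H(\phi_sP)\overline{G(P)}$ proves Proposition 6(a).

For (b) let $\tilde M=M$. Given a real $\zeta\in C_c^\infty(0,1)$ of integral 1, put
$$H^{(\ell)}=\int\zeta(u)\,U_{\ell u}H\,du.$$
Write $\partial_f$ for the derivative with respect to $\rho$ in the direction $f$. Thus $\partial_1$ is the derivative in the direction of the constant function.

**Lemma 8.** *Let $\rho,H,f_1,\dots,f_k$ lie in a bounded subset of $W^2(M)$, with $H$ and the $f_i$ of zero mean. If $\ell\ge1$ and $|\lambda|\sqrt\ell\le2$, then*
$$\|\partial_1^j\partial_{f_1}\cdots\partial_{f_k}H^{(\ell)}\|_\infty\ll_{j,k}\ell^{-1/2}(|\lambda|\ell)^j(|\lambda|\sqrt\ell)^k\log^{k+3}2\ell .$$

*Proof.* The value at $P$ is $\ell^{-1}\int_0^\ell ab$, where $a(u)=e^{-i\lambda\bar\rho u}H(\phi_uP)$ and
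$$b(u)=\zeta(u/\ell)\,e^{-i\lambda\mathcal S_u(\rho-\bar\rho)(P)}(-i\lambda u)^j\prod_{l=1}^k\big(-i\lambda\mathcal S_uf_l(P)\big).$$
Put $A=(|\lambda|\ell)^j(|\lambda|\sqrt\ell)^k\log^{k+1}2\ell$. For $u,v\in[0,\ell]$, Lemma 1(b) gives
$$\Big|\int_u^va\Big|\ll|v-u|^{1/2}\log2\ell,\qquad|b|\ll A,\qquad|b(u)-b(v)|\ll A\,(|u-v|/\ell)^{1/2}.$$

We now use Young's dyadic argument. Divide $[0,\ell]$ into $2^d$ equal intervals, and let $b_d$ be the step function agreeing with $b$ at their left endpoints. Then $\int ab_0$ and each $\int a(b_{d+1}-b_d)$ are $O(A\sqrt\ell\log2\ell)$. Once $2^d\ge\ell$, the remainder $\int a(b-b_d)$ is $O(A\sqrt\ell)$, because $a$ is bounded. Summing these $O(\log2\ell)$ terms proves the lemma. ∎

*Proof of Proposition 6(b).* Normalise $\|H\|_2=\|G\|_2=1$, and let $\varepsilon$ be small. By (a) we may assume $|\lambda|\le1$. Choose $\zeta$ whose moments of orders $1,\dots,\lceil10/\varepsilon\rceil$ vanish.

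By unitarity, $I_T(\lambda;H^{(\ell)},G^{(\ell)})$ is obtained from $I_T(\lambda;H,G)$ by replacing $\chi(s/T)$ with
$$\iint\zeta(u)\zeta(v)\,\chi\big((s-\ell u+\ell v)/T\big)\,du\,dv.$$
For $1\le\ell\le T^{1-\varepsilon}$, Taylor's formula shows that the two weights differ by $O(T^{-10})$. Both vanish for $|s|>3T$. Hence
$$I_T(\lambda;H,G)=I_T(\lambda;H^{(\ell)},G^{(\ell)})+O(T^{-5}).\tag{14}$$
This remains true after applying up to three derivatives $\partial_f$, since each costs at most a factor $O(T)$ in an error of size $O(T^{-9})$.

First take $\ell=T^{1-\varepsilon}$. Lemmas 1 and 8 give a deterministic bound: for $0\le k\le3$ and $f_i$ as in Lemma 8,
$$|\partial_{f_1}\cdots\partial_{f_k}I_T(\lambda;H,G)|\ll T^{2\varepsilon}(|\lambda|\sqrt T)^k+T^{-5}\qquad\text{if }|\lambda|\le2T^{-(1-\varepsilon)/2}.\tag{15}$$
Since $\varepsilon$ is arbitrary, the case $k=0$ covers the range $L^2\ge T^{1-\varepsilon}$.

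If $L^2<T^{1-\varepsilon}$, take $\ell=L^2$. By Lemma 8, the amplitude $\mathcal A=\ell\,\chi(s/T)H^{(\ell)}(\phi_sP)\overline{G^{(\ell)}(P)}$ satisfies the hypotheses of Lemma 7. With (14), we get
$$\mathbb E|I_T(\lambda;H,G)|^2\ll\ell^{-2}\,T^{\varepsilon-1}\ell L^4=T^{\varepsilon-1}L^2.\qquad∎$$

## 6. Decay of correlations and the spectrum

### Proof of Theorem B(i) and (ii)

Let $\mathcal N_T(\lambda)$ be the norm of the form $I_T(\lambda;\cdot,\cdot)$ on the zero-mean subspace of $W^4(M)$. The inclusion $W^4\subset W^2$ is Hilbert–Schmidt. Summing Proposition 6(b) over pairs from an orthonormal basis gives
$$\mathbb E\,\mathcal N_T(\lambda)^2\ll T^\varepsilon\min\{1,(1+\lambda^{-2})/T\}.$$
Integrate in $\lambda$, and apply Markov's inequality and Borel–Cantelli. Almost surely, for every $\varepsilon>0$ and all $T=2,4,8,\dots$,
$$\int\frac{\mathcal N_T(\lambda)}{1+\lambda^2}\,d\lambda+\int\frac{\mathcal N_T(\lambda)^2}{(1+\lambda^2)^2}\,d\lambda\le C(\rho,\varepsilon)\,T^{-1/2+\varepsilon}.\tag{16}$$

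Fix such a $\rho>0$, and centred $h,g$ with $\|h\|_6=\|g\|_6=1$. Since $C_{h,g}(-t)=\overline{C_{g,h}(t)}$, we need only treat large positive $t$. The function $h'=(1-V^2)h$ is centred, and $\|h'\rho\|_4\ll1$. Moreover
$$C_{h,g}=k*C_{h',g},\qquad k(t)=\tfrac12e^{-|t|},\qquad\hat k(\lambda)=(1+\lambda^2)^{-1}.$$

We have $\sum_T\chi(s/T)=1$ for $s\ge2$, and $\tau(\cdot,t)\asymp t$. So on $[t/2,4t]$ the function $C_{h',g}$ is a sum of $O(1)$ functions $C^T_{h',g}$ with $T\asymp t$. All these functions are bounded. Hence on $[t,2t]$,
$$C_{h,g}=\sum_{T\asymp t}k*C^T_{h',g}+O(e^{-t/2}).$$
By (13) and (16), Fourier inversion gives (i) and Plancherel's theorem gives (ii). ∎

### Proof of Theorem B(iv) and of the spectral part of Theorem C

We work on $\tilde M$. For non-random $H,G$ bounded by 1, put
$$J_T(\lambda;H,G)=\int\chi_0(s/T)\langle U_sH,G\rangle\,ds.$$
Then $J_T-J_{T/2}=I_T(\lambda;H,G)+\overline{I_T(\lambda;G,H)}$. By Proposition 6(a), almost surely $J_T$ converges in $L^1_{\rm loc}(\mathbb R\setminus\{0\})$ along dyadic $T$. The limit $J_\infty$ satisfies
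$$\mathbb E\int_\Omega|J_\infty-J_T|\,d\lambda\ll_\Omega T^{-1/3}\tag{17}$$
for compact $\Omega\not\ni0$, uniformly in $H,G$.

Suppose $\rho>0$, and put $h=H/\rho$ and $g=G/\rho$. As in (13), the $J_T$ are Fourier transforms of functions converging boundedly to $C_{h,g}$. So on $\mathbb R\setminus\{0\}$ the spectral measure of $(h,g)$ has density $J_\infty/2\pi$.

Apply this to a fixed countable family of $H$ with dense span. The flow $\psi_t$ is ergodic, because the nilflow is [AGH]. So almost surely its spectrum on the orthogonal complement of the constants is absolutely continuous. That space is then a direct integral $\int^\oplus\mathcal H_\lambda\,d\lambda$, and the spectral densities are the fibrewise inner products. It remains to show that $\dim\mathcal H_\lambda=\infty$ for almost every $\lambda$. As in [FFK], we use nearly orthogonal test functions.

Fix a non-negative $\kappa_0\in C_c^\infty(0,1/2)$ of integral 1, and an integer $d$. For $1\le a\le d$, let $H_a^n$ be the lift to $\tilde M$ of $\kappa_0(u)e(anz)$. Split $J_T(\lambda;H^n_a,H^n_b)$ according to the number $N\in\mathbb Z$ of crossings of the section $\Sigma=\pi^{-1}\{u=0\}$.

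The $N$th term is the integral of a bounded function, independent of $n$, against a unimodular multiple of $e_{naKN,\,n(a-b)}$. By the Riemann–Lebesgue lemma it tends to $0$ as $n\to\infty$, unless $N=0$ and $a=b$. Therefore, for fixed $T$,
$$J_T(\lambda;H^n_a,H^n_b)\to\delta_{ab}\,\Gamma(\lambda),\qquad\Gamma(\lambda)=\int_\Sigma\Big|\int\kappa_0(u)e^{-i\lambda\mathcal S_u\rho(P)}du\Big|^2dP,$$
where $dP$ is the induced probability measure on $\Sigma$.

By (17) and dominated convergence, $J_\infty(\lambda;H^n_a,H^n_b)\to\delta_{ab}\Gamma(\lambda)$ in $L^1(\mathbb P\times d\lambda|_\Omega)$. A subsequence converges almost everywhere. The function $\Gamma$ is real analytic with $\Gamma(0)=1$, so it is positive almost everywhere.

Thus almost surely, for almost every $\lambda\in\Omega$, some $d$ vectors of $\mathcal H_\lambda$ have an invertible Gram matrix. Let $d\to\infty$, and exhaust $\mathbb R\setminus\{0\}$ by countably many sets $\Omega$. ∎

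## 7. Sharpness: proof of Theorem B(iii)

**Resonant times.** We claim there are integers $q\to\infty$ and $p$ such that $v_q=2Kq(q\theta-p)$ converges to a limit $v\notin\mathbb Z\setminus\{0\}$.

Let $p_k/q_k$ be the convergents and $\delta_k=q_k\theta-p_k$. The quadratic forms
$$(a,b)\mapsto2K(aq_k+bq_{k-1})(a\delta_k+b\delta_{k-1})$$
have bounded coefficients and discriminant $4K^2$. Pass to a convergent subsequence. Either the limit form takes a non-integer value on $\mathbb Z^2$, or it is integral with square discriminant, and then it vanishes at a non-zero integer vector.

In either case, call that vector $(a,b)$ and take $(q,p)=\pm(aq_k+bq_{k-1},\,ap_k+bp_{k-1})$ with $q\ge0$. Since $q\theta-p$ is non-zero and tends to $0$, we have $q\to\infty$. This proves the claim. From now on $T=2q$.

**A computation.** Write $R^k(x,z)=(x_k,z_k)$, so that $z_k=z+k(Kx+\beta)+K\theta k(k-1)/2$. For $N\geq 1$ put
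$$a_N=\int_{\mathbb T^2}(S_N\cos4\pi z)^2\,e(z_N-z_0)=\frac12\sum_{k,k'<N}\int_{\mathbb T^2}e(2z_k-2z_{k'}+z_N-z_0).$$
Only the terms with $k'=k+N/2$ survive, and their phase is $K\theta(N^2/4-kN)$. So $a_N=0$ for odd $N$, and
$$|a_N|=\frac12\Big|\sum_{k<N/2}e(KN\theta k)\Big|\qquad\text{for even }N.$$
In particular $|a_T|\sim\frac q2\big|\int_0^1e(vx)\,dx\big|\gg T$.

Fix $0<\varepsilon<1/10$ and put $L=T^{1/2+\varepsilon}$. We have $\|KT\theta\|\ll1/T$. So for $0<|N-T|\ll L$, (D1) gives $|a_N|\ll1/\|K(N-T)\theta\|$. As in (8), it follows that
$$\sum_{0<|N-T|\ll L}|a_N|\ll L\log^3T=o(T).\tag{18}$$

**The lower bound.** Let $H=\kappa_0(u)e(z)$ and $f=(\cos4\pi z)^\sharp$. Condition on all coefficients except $\xi=\xi_{0,2}$, the coefficient of $\sigma_2f$. This fixes $\bar\rho$, which we may assume positive. Put $t_0=\bar\rho T$. Choose an even $w\in C_c^\infty(-1,1)$ with $w(x)=x^2$ near $0$, and define
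$$\mathcal W(\rho)=\iint\chi(s/T)\,w\Big(\frac{\mathcal S_s\rho-t_0}L\Big)H\circ\phi_s\,\bar H\,d\mu\,ds=\frac L{2\pi}\int\hat w(L\lambda)e^{i\lambda t_0}I_T(\lambda;H,H)\,d\lambda .$$
For large $T$, Lemma 1 shows that $\chi(s/T)=1$ wherever the factor $w$ is non-zero. So if $\rho>0$ and $h=H/\rho$, then $h$ is smooth and centred, and
$$\mathcal W(\rho)=\int w\big((t-t_0)/L\big)\,C_{h,h}(t)\,dt.\tag{19}$$

Use (15), with $\varepsilon/4$ in place of $\varepsilon$, for $|\lambda|\le T^{-1/2}$. For larger $|\lambda|$ use the trivial bound and the rapid decay of $\hat w$. This shows that third derivatives of $\mathcal W$ in zero-mean directions are
$$O\big(T^{\varepsilon/2}(\sqrt T/L)^3\big)=O(T^{-5\varepsilon/2}),$$
uniformly on bounded subsets of $W^2$. Integrating along the segment from $\bar\rho$ to $\rho$ gives
$$\partial_f^2\mathcal W(\rho)=\partial_f^2\mathcal W(\bar\rho)+O(T^{-5\varepsilon/2}).$$

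Since $\kappa_0$ is supported in $(0,1/2)$ and $\kappa$ in $(1/2,1)$,
$$\partial_f^2\mathcal W(\bar\rho)=L^{-2}\sum_Na_N\iint\kappa_0(u)\kappa_0(u')\,w''\Big(\frac{\bar\rho\,(N-T+u'-u)}L\Big)du\,du'.$$
By (18) this equals $L^{-2}(2a_T+o(T))$, which has modulus $\gg T^{-2\varepsilon}$.

So, after multiplying $\mathcal W$ by a unimodular number independent of $\xi$, its real part has second derivative $\gg T^{-2\varepsilon}$ in $\xi$. This holds on a fixed interval containing the support of the density. Hence the conditional probability that $|\mathcal W|\le T^{-3\varepsilon}$ is $O(T^{-\varepsilon/2})$. Almost surely, therefore, $|\mathcal W|>T^{-3\varepsilon}$ for infinitely many $T$. For these $T$, (19) and Cauchy–Schwarz give
$$\sup_{|t-t_0|\le L}|C_{h,h}(t)|\gg T^{-1/2-4\varepsilon},\qquad\int_{|t-t_0|\le L}|C_{h,h}(t)|^2dt\gg T^{-1/2-7\varepsilon}.$$
Letting $\varepsilon\to0$ along a sequence proves (iii). ∎

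## 8. The rate in Theorem C

We first show that, for zero-mean $H$ on $\tilde M$,
$$\|\mathcal S_sH\|_0\ll\sqrt s\,\|H\|_4.\tag{20}$$
The part of $H$ coming from the toral factor is an $L^2$ coboundary, by (D1). The orthogonal complement of the toral factor splits into $\mathcal G$-invariant spaces $\mathcal H_{k,\vartheta}$, $k\ge2$. On $\mathcal H_{k,\vartheta}$, the group $\mathcal G_{k+1}$ acts trivially, and $\mathcal G_k$ acts by a non-trivial character $\exp Y\mapsto e(\vartheta(Y))$ that is trivial on the lattice. These spaces are orthogonal in all Sobolev norms defined by invariant vector fields.

Write $X\equiv X_1+\theta X_2$ modulo $\mathfrak g_2$, with $X_1,X_2$ rational generators. For some $Y$ in a fixed rational basis of $\mathfrak g_{k-1}$, the numbers $\vartheta([X_1,Y])$ and $\vartheta([X_2,Y])$ are not both zero. They are rationals of size $O(|\vartheta|)$ with bounded denominators. So $c=\vartheta([X,Y])$ satisfies $|c|\gg|\vartheta|^{-2}$, by (D1).

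On $\mathcal H_{k,\vartheta}$ we have
$$Y(H\circ\phi_s)=(YH)\circ\phi_s-2\pi isc\,H\circ\phi_s.$$
Two integrations by parts give
$$|\langle H\circ\phi_s,H\rangle|\ll s^{-2}|\vartheta|^4\|H\|_2^2\ll s^{-2}\|H\|_4^2.$$
Summing over $k$ and $\vartheta$ shows that the correlations off the toral factor are integrable. This proves (20).

Next let $L\geq 2$, and decompose $[0,s]$, for $s\le CL$, into dyadic blocks and a piece of length at most 1. By (20), at each of the $O(\log L)$ scales the maximum over the blocks has $L^2$ norm $O(\sqrt L\|H\|_4)$. This is the Rademacher–Menshov argument. Since $\tau(\cdot,L)\ll L$, the averages in (5) satisfy
$$\|h_L\|_0\ll L^{-1/2}\log L\,\|h\|_r\qquad\text{for centred }h.\tag{21}$$

Now take centred $h,g$ with $\|h\|_r=\|g\|_r=1$. Let $t$ be large and $L=t^{1/5}$. Split the spectral integral for $C_{h,g}(t)$ using the weights $\chi_0(L\lambda)$ and $1-\chi_0(L\lambda)$.

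On the support of the first weight, the multiplier $L^{-1}\int_0^Le^{i\lambda s}ds$ is bounded away from zero. By Cauchy–Schwarz and (21), the first part is $O(\|h_L\|_0\|g_L\|_0)=O(t^{-1/5}\log^2t)$.

The second part is $(k_L*C_{h',g})(t)$, where $h'=(1-V^2)h$ and $\hat k_L(\lambda)=(1-\chi_0(L\lambda))/(1+\lambda^2)$. The kernel $k_L$ decays rapidly at scale $L$, so $\int_{|u|\ge t/2}|k_L|\ll t^{-1}$. As in §6, the second part is
$$\ll t^{-1}+\sum_{T\asymp t}\ \int_{|\lambda|\ge T^{-1/5-\varepsilon}}\frac{\mathcal N_T(\lambda)}{1+\lambda^2}\,d\lambda .$$
Here $T$ is dyadic, and $\mathcal N_T(\lambda)$ now denotes the norm of $I_T(\lambda;\cdot,\cdot)$ on $W^{r-2}(\tilde M)$.

Since $r-2>\dim\tilde M$, the inclusion $W^{r-2}\subset W^{(r-2)/2}$ is Hilbert–Schmidt, and the latter space embeds in $L^\infty$. Proposition 6(a) therefore gives $\mathbb E\,\mathcal N_T(\lambda)\ll T^{\varepsilon-1/2}(1+1/|\lambda|)^{5/2}$. So the integral above has expectation
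$$O(T^{-1/2+3/10+3\varepsilon})=O(T^{-1/5+3\varepsilon}).$$
Markov's inequality and Borel–Cantelli complete the proof of Theorem C. ∎
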